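\documentclass[11pt,reqno]{amsart}

\usepackage[T1]{fontenc}
\usepackage{mathpazo}
\usepackage{microtype}
\usepackage[margin=1.10in]{geometry}
\usepackage{amsmath,amssymb,amsfonts,mathtools,mathrsfs}
\usepackage{tikz}
\usepackage[colorlinks=true,linkcolor=black,citecolor=blue!65!black]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cN}{\mathcal{N}}

\title[Singular times have dimension zero]{Singular times in nutrient consumption and in the Stefan problem have dimension zero}
\author{Claude}
\date{Autonomous unpublished manuscript}

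\begin{document}

\begin{abstract}
We consider the depletion interface of a nutrient consumed at a constant rate, that is, the free boundary of the parabolic obstacle problem. For solutions that are strictly monotone in time, we prove that the interface is $C^\infty$ outside a set of times of Hausdorff dimension zero, in every space dimension. The result covers the one-phase Stefan problem, where the singular times were known to have dimension at most $1/2$ in $\R^3$ and measure zero in $\R^4$. Without any monotonicity, we show that the time derivative is continuous outside a set of times of dimension zero. The proof traps the singular set in a semialgebraic set of bounded complexity, on each component of which time is almost constant. As an application, we obtain the regularity of the whole joint interface of a tumor growth system outside the singular times.
\end{abstract}

\maketitle
\tableofcontents

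\section{Introduction}

This paper concerns the singularities of the interface that encloses a nutrient-depleted region. Ara\'ujo, Teymurazyan and Urbano \cite{ATU26} derived from tumor growth models (see, for example, \cite{JKT23,PQV14}) the prototype system
\begin{equation}\label{system}
\left\{
\begin{array}{rcl}
\Delta u-u_t&=&v^\gamma\\
\Delta v-v_t&=&v^\theta,
\end{array}
\right.
\end{equation}
in which $u\ge0$ is the defect of the cell density and $v\ge0$ is the nutrient. For $\gamma,\theta\in(0,1)$, they proved that the joint free boundary is regular near points with a half-space blow-up. This leaves open how often the remaining, singular, points occur. We study that question at the endpoint $\theta=0$ of zero-order kinetics, where the nutrient solves the parabolic obstacle problem
\begin{equation}\label{eq}
\Delta v-v_t=\chi_{\{v>0\}},\qquad v\ge0.
\end{equation}

The stationary solution $x_n^2/2$ is singular at all times, so some motion has to be assumed. We call $v$ \emph{strictly monotone} if
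$$
v_t<0\ \text{ in }\{v>0\}\qquad\text{or}\qquad v_t>0\ \text{ in }\{v>0\}.
$$
The first case describes the depletion of a tissue \cite{CG72}, and is also the obstacle form of the supercooled Stefan problem. The second describes replenishment, and is the classical one-phase Stefan problem, with $v_t$ as the temperature.

The free boundary of \eqref{eq} is smooth outside a closed singular set $\Sigma$ \cite{C77,CPS04,KN77}, and blow-ups at singular points are unique \cite{B06,LM15}. Our object is the set of \emph{singular times}
$$
\mathcal S:=\{t:\ (x,t)\in\Sigma\text{ for some }x\}.
$$
For the Stefan problem, Figalli, Ros-Oton and Serra \cite{FRS24} proved that $\Sigma$ has parabolic dimension at most $n-1$ (see \cite{MR26} for general obstacles), that $\dim_{\mathcal H}\mathcal S=0$ if $n=2$, and that $\dim_{\mathcal H}\mathcal S\le1/2$ if $n=3$. Colombo \cite{Col} showed that $\mathcal S$ has measure zero if $n=4$. To our knowledge, smoothness for almost every time was open for $n\ge5$. As pointed out in \cite{CCT26}, the obstruction lies in the lower strata of $\Sigma$. For the supercooled problem, Engelstein, Kim and Mu\~noz \cite{EKM} estimated the dimension of the singular set and showed that jumps of the front occur on a set of times of dimension zero.

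Our main result, Theorem \ref{main}, is that every strictly monotone solution of \eqref{eq} satisfies
$$
\dim_{\mathcal H}\mathcal S=0\qquad\text{in every dimension }n.
$$
Even the packing dimension of $\mathcal S$ vanishes. For arbitrary solutions, we prove in Theorem \ref{continuity} that $v_t$ is continuous outside a set of times of dimension zero; continuity for almost every time goes back to \cite{BDM06} in one dimension. For \eqref{system} with $\theta=0$ and a strictly monotone nutrient, it follows that the whole joint free boundary is a smooth hypersurface at every time outside $\mathcal S$ (Corollary \ref{joint}).

At a point of the lower strata, the convergence to the blow-up is slower than any power of the scale, so that no Taylor expansion is available. We therefore compare $v$ with its own translates. We first show that, at a time $s$ before such a singularity, the nearby free boundary is smooth at the scale $s^{1/2+\eps}$, for every $\eps>0$. Next, consider the translations $z$ of size at most $r$ for which $v(z+\cdot)$ stays close to $v$ down to the scale $r^M$. They include all the nearby singular points. On this set of translations, we prove that
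$$
v(z+X)-v(X)=P_X(z)+O(r^{2M+2})
$$
for $X$ in a suitable region, where $P_X$ is a polynomial whose degree depends only on $M$. The coefficients of $P_X$ are not controlled, and they do not need to be: the bound on the degree already limits the number of connected pieces to be considered. On each piece, time varies by at most $Cr^M$. The use of semialgebraic approximation is inspired by Yomdin's work on Sard's theorem and on entropy \cite{Y83,Y87}.

The remaining singular points, which we call double, form the top stratum. There we establish a cubic expansion, split the solution into two smooth fronts, and estimate the critical values of their collision time. For the Stefan problem, the expansion and the splitting belong to the analysis of \cite{FRS24,Col}. We give full proofs, since we need the expansion without a sign on $v_t$.

\begin{figure}[ht]
\centering
\begin{tikzpicture}[font=\small,
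box/.style={draw,rounded corners=3pt,align=center,inner sep=6pt,text width=5cm}]
\node[box] (S) at (0,0) {singular set $\Sigma$};
\node[box] (A) at (-3.4,-1.6) {active points\\ \textit{semialgebraic trapping}};
\node[box] (D) at (3.4,-1.6) {double points\\ \textit{two colliding fronts}};
\node[box] (T) at (0,-3.2) {$\dim\mathcal S=0$};
\draw[thick] (S)--(A) (S)--(D) (A)--(T) (D)--(T);
\end{tikzpicture}
\caption{The two kinds of singular points of a strictly monotone solution.}
\end{figure}

Section \ref{s2} collects the notation and the known results that we use. Section \ref{s3} contains lower bounds for the time derivative, and Section \ref{s4} the regularity of the interface before a singularity. The polynomial approximation is carried out in Section \ref{s5}. Double points are treated in Section \ref{s6}, and the main results are proved in Section \ref{s7}.

\section{Preliminaries}\label{s2}

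We fix the notation and state the facts about \eqref{eq} and about semialgebraic sets on which the proofs rest.

\subsection*{The parabolic setting}
Let $n\ge2$ and $H:=\Delta-\partial_t$. For $z=(x,t)$, put $|z|:=\max\{|x|,|t|^{1/2}\}$, and let
$$
Q_\rho:=B_\rho\times(-\rho^2,\rho^2),\qquad Q_\rho^-:=B_\rho\times(-\rho^2,0],\qquad
\|\phi\|_\rho:=\|\phi\|_{L^\infty(Q_\rho^-)}.
$$
The translated cylinders are $Q_\rho(z)$ and $Q^-_\rho(z)$. We write $x=(x',x_n)$, $\pi(x,t):=t$, and
$$
v^z:=v(z+\cdot),\qquad v_{\rho,z}(x,t):=\rho^{-2}v^z(\rho x,\rho^2t).
$$

Two elementary estimates will be used repeatedly. If $|\phi|$ is bounded and subcaloric in $Q_{2\rho}^-$, and $E\subset Q^-_{2\rho}$ is measurable, the mean value inequality gives
\begin{equation}\label{mean}
\|\phi\|_\rho\le C_n\sup_E|\phi|+C_n\frac{|Q_{2\rho}^-\setminus E|}{|Q_{2\rho}^-|}\,\|\phi\|_{2\rho}.
\end{equation}
Next, with $s=-t$, the function $s^{-n/4}e^{|x|^2/8s}$ is supercaloric. Let $0<s_1<s_2\le1$, and let $\Psi$ be continuous and subcaloric on $\{s_1\le s\le s_2,\ |x|\le R\sqrt s\}$, with $0\le\Psi\le K$ and $\Psi=0$ for $s=s_2$. Then, by comparison,
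\begin{equation}\label{local}
\Psi(x,-s)\le Ks^{-n/4}\exp\Big(\frac{|x|^2}{8s}-\frac{R^2}{8}\Big).
\end{equation}

\subsection*{Solutions and blow-ups}
A solution is a function in $W^{2,1}_{q,\mathrm{loc}}$, for all $q<\infty$, that satisfies \eqref{eq} almost everywhere in an open set. Its free boundary is $\Gamma_v:=\partial\{v>0\}$. By Kato's inequality, $|v_1-v_2|$ is subcaloric for any two solutions. Taking difference quotients, the same holds for $|x_0\cdot Dv+t_0v_t|$, for any fixed $(x_0,t_0)$. Let
$$
\mathcal P:=\{\tfrac12x\cdot Ax-mt:\ A\ge0,\ m\ge0,\ \operatorname{tr}A+m=1\}.
$$
We say that $v$ is \emph{$\delta$-flat in $Q_\rho(z)$}, in the direction $e\in\mathbb S^{n-1}$, if $|v_{\rho,z}-\frac12(x\cdot e)_+^2|\le\delta$ in $Q_1$. The following facts do not require monotonicity.

\begin{itemize}
\item[(F1)] \cite{CPS04} The derivatives $D^2v$ and $v_t$ are locally bounded. In particular, $\sqrt v$ is locally Lipschitz for the parabolic distance. Moreover, $\|v^z\|_\rho\ge c_n\rho^2$ at each $z\in\overline{\{v>0\}}$.
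\item[(F2)] \cite{B06,CPS04,LM15} At each $z\in\Gamma_v$, as $\rho\to0$, the rescalings $v_{\rho,z}$ converge locally uniformly in $\{t\le0\}$, either to $\frac12(x\cdot e)_+^2$ or to some $p\in\mathcal P$. The point is called \emph{regular} or \emph{singular} accordingly, and $\Sigma$ is the set of singular points.
\item[(F3)] \cite{CPS04,KN77} There is $\delta_0=\delta_0(n)>0$ such that, if $v$ is $\delta_0$-flat in $Q_1$ in the direction $e_n$, then $\{v>0\}=\{x_n>G(x',t)\}$ in $Q_{1/2}$. The function $G$ and the restriction of $v$ to $\{x_n\ge G\}\cap Q_{1/2}$ are smooth, with $C^k$ norms bounded by $C(n,k)$, and this restriction satisfies $\partial_{nn}v\ge1/2$. All points of $\Gamma_v\cap Q_{1/2}$ are regular.
\end{itemize}
If the limit in (F2) does not depend on $t$, the convergence holds in $\R^{n+1}$, by forward uniqueness among solutions of quadratic growth.

\begin{definition}
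A singular point $z$ is \emph{double} if its blow-up is $\frac12(x\cdot e)^2$ for some $e\in\mathbb S^{n-1}$. It is \emph{active} if it is not double and, for every $\eps>0$, one has $\|\partial_tv^z\|_\rho\ge\rho^\eps$ for all small $\rho$.
\end{definition}

When studying a singular point, we place it at the origin, denote its blow-up by $p$, and rescale so that $v$, $D^2v$ and $v_t$ are bounded in $Q_4$. Constants may depend on $v$ and on parameters that have been fixed, but not on the scales under consideration.

\subsection*{Self-similar variables}
Let $\langle\cdot,\cdot\rangle$ and $\|\cdot\|$ be the scalar product and the norm of $L^2$ for the Gaussian measure $(4\pi)^{-n/2}e^{-|y|^2/4}dy$. The corresponding space $H^1$ embeds compactly in $L^2$. Put
$$
W_\lambda(\phi,\psi):=\langle D\phi,D\psi\rangle-\tfrac\lambda2\langle\phi,\psi\rangle,\qquad W_\lambda(\phi):=W_\lambda(\phi,\phi).
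$$
We identify a parabolically homogeneous function with its trace at $t=-1$. The kernel of $W_\lambda$ consists of the homogeneous caloric polynomials of degree $\lambda$.

Let $0\in\Sigma$, and let $\zeta\in C_c^\infty(B_1)$ be nonnegative and equal to one on $B_{1/2}$. For $\lambda\in\{2,3\}$ and $(x,t)=(e^{-\tau/2}y,-e^{-\tau})$, set
$$
\omega_\lambda(y,\tau):=e^{\lambda\tau/2}\zeta(x)(v-p)(x,t),\qquad
\mu_\lambda(y,\tau):=e^{(\lambda-2)\tau/2}\chi_{\{v=0,\ |x|<1/2\}}(x,t).
$$
A dot stands for $\partial_\tau$, and $\cO$ for any quantity that is $O(e^{-k\tau})$ for every $k$. Since $H(v-p)=-\chi_{\{v=0\}}$, for every $\psi\in H^1$,
\begin{equation}\label{flow}
\langle\dot\omega_\lambda,\psi\rangle=-W_\lambda(\omega_\lambda,\psi)+\langle\mu_\lambda,\psi\rangle+\cO\|\psi\|.
\end{equation}
Almost everywhere on $\{\mu_\lambda>0\}$ we have $\omega_\lambda=-e^{(\lambda-2)\tau/2}p\le0$ and $\dot\omega_\lambda\le0$. This gives the monotonicity formulas of Weiss type \cite{W99}
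\begin{equation}\label{weiss}
\frac{d}{d\tau}W_\lambda(\omega_\lambda)\le-2\|\dot\omega_\lambda\|^2+\cO.
\end{equation}

\begin{lemma}\label{rigid}
Let $U$ be a solution in $\R^{n+1}$, with $D^2U$ and $U_t$ bounded, for which the origin is singular. If $\|U-p\|_\rho=o(\rho^2)$ as $\rho\to\infty$, for some $p\in\mathcal P$, then $U=p$ in $\{t\le0\}$.
\end{lemma}

\begin{proof}
Define $\omega_2$ from $U-p$, without a cutoff. Then \eqref{weiss} holds for all $\tau\in\R$ with no error term. As $\tau\to-\infty$, $\omega_2$ tends to zero in $H^1$. As $\tau\to+\infty$, it tends to a difference of two elements of $\mathcal P$, which lies in the kernel of $W_2$. Hence $W_2(\omega_2)$ vanishes at both ends, so $\dot\omega_2=0$ and $\omega_2=0$.
\end{proof}

\subsection*{Semialgebraic sets}
We use the following bound \cite[Chapter 4]{YC04}.
\begin{itemize}
\item[(S)] Let $A$ be a subset of the closed unit ball of $\R^d$ defined by at most $K$ polynomial equations and inequalities of degree at most $K$. Then $A$ has at most $C(d,K)$ connected components, and any two points of a component are joined in it by a piecewise smooth curve of length at most $C(d,K)$.
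\end{itemize}
The constant does not depend on the coefficients of the polynomials.

\section{Nondegeneracy in time and consequences}\label{s3}

Monotonicity enters the paper only through the first lemma of this section. The second one shows that, at an active point, an approximate period of $v$ must have a very small time component.

\begin{lemma}\label{hopf}
Let $0\in\Sigma$ and $p=\frac12x\cdot Ax-mt$. If $m>0$, the origin is active. If $v$ is strictly monotone, the origin is active or double. In the latter case, with $p=x_n^2/2$, one has
$$
|v_t(\pm\rho e_n,-\rho^2)|\ge\rho^{1+\eps}
$$
for every $\eps>0$ and all small $\rho$.
\end{lemma}

\begin{proof}
If $m>0$, then $v_t(0,-\rho^2)\to-m$ by interior estimates. Let $m=0$, and let $v$ be strictly monotone, so that $\phi:=|v_t|$ is positive and caloric in $\{v>0\}$. Put $L:=\ker A$, take a unit vector $e\perp L$, and set $X_\rho:=(\rho e,-\rho^2)$. Let $\iota=1$ if $L$ is a hyperplane, and $\iota=0$ otherwise.

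Let $h_\delta$ be caloric in $(B_2\cap\{\operatorname{dist}(\cdot,L)>\delta\})\times(-1/2,0]$, with zero lateral data and initial datum $\chi_{B_{1/4}(e)}$. For small $\rho$, the rescaling $v_{\rho,0}$ is positive on this set. By the Harnack inequality and comparison,
$$
\phi(X_{\kappa\rho})\ge c_nh_\delta(X_\kappa)\phi(X_\rho),\qquad0<\kappa<1/2.
$$
As $\delta\to0$, the functions $h_\delta$ increase to the solution in $B_2\setminus L$. If $\iota=0$, this is the solution in $B_2$, because $L$ has zero capacity. If $\iota=1$, it is the solution in a half-ball. In both cases, its value at $X_\kappa$ is at least $c_n\kappa^\iota$. Choosing first $\kappa$ and then $\delta$ small, we get $\phi(X_{\kappa\rho})\ge\kappa^{\iota+\eps/2}\phi(X_\rho)$ for all small $\rho$. By iteration, $\phi(X_\rho)\ge c\rho^{\iota+\eps/2}$.
\end{proof}

\begin{lemma}\label{period}
Let the origin be active, and let $\eps\in(0,1)$. If $\rho$ is small and $z=(x,t)$ satisfies $|z|\le\rho^{1+\eps}$, then
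$$
|t|\le\rho^{-\eps}\|v^z-v\|_\rho+\rho^3.
$$
\end{lemma}

\begin{proof}
Put $\mathcal E:=\|v^z-v\|_\rho+\rho^4$, and let $\psi:=x\cdot Dv+tv_t$ be the derivative of $v$ along the fixed vector $z$. Fix a small $\delta>0$. Let
$$
\rho^{1+\eps/2}\le\sigma\le\rho/2,\qquad X\in E_\sigma:=Q_\sigma^-\cap\{p>\delta\sigma^2\}.
$$
By (F1) and (F2), $v$ is positive in $Q_{c\sigma}(X)$. Fix an integer $N\ge8/\eps$. By interior estimates, the function $F(k):=v(X+kz)$ satisfies
$$
|F^{(N+1)}|\le C(|z|/\sigma)^{N+1}\le C\rho^4\quad\text{on }[-N,N].
$$
Consider the nodes $0,1,\dots,N$ if $t\le0$, and $-N,\dots,0$ if $t>0$. The corresponding points $X+kz$ lie in $Q_\rho^-$, so the values of $F$ at consecutive nodes differ by at most $\mathcal E$. Lagrange interpolation gives $|\psi(X)|=|F'(0)|\le C\mathcal E$.

Since $p>0$ almost everywhere in $\{t<0\}$, we may choose $\delta$ so that \eqref{mean} yields
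$$
\|\psi\|_{\sigma/2}\le C\mathcal E+2^{-10/\eps}\|\psi\|_\sigma.
$$
This can be iterated at least $\frac\eps2\log_2(1/\rho)-2$ times, starting from $\sigma=\rho/2$. As $\psi$ is bounded, we obtain $\|\psi\|_{\rho^4}\le C\mathcal E$. Finally, $\|Dv\|_{\rho^4}\le C\rho^4$ and the origin is active, so
$$
|t|\rho^{\eps/2}\le|t|\,\|v_t\|_{\rho^4}\le\|\psi\|_{\rho^4}+C\rho^4\le C\mathcal E.
$$
The claim follows for small $\rho$.
\end{proof}

\section{Regularity before a singularity}\label{s4}

Throughout this section, the origin is singular and not double. Thus $\{p=0\}\cap\{t<0\}$ is either empty or equal to $L\times(-\infty,0)$, with $L$ a subspace of codimension at least two. In both cases, it is removable for bounded caloric functions. We use this to prove a dichotomy for nearby points: either $v$ is flat around them, or they are approximate periods of $v$.

\subsection*{A growth dichotomy}

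\begin{lemma}\label{three}
For each $\lambda\in(1,2)$ there is $\delta\in(0,1)$ with the following property. Let $0<\rho_0\le\rho_1$, and let $\phi$ be continuous on $\overline{Q_{\rho_1}^-}$, with $|\phi|$ subcaloric. Assume that $\phi$ is caloric in $Q_\rho^-\cap\{p>\delta\rho^2\}$ for every $\rho\in[\rho_0,\rho_1]$. Then the maximum of $\rho^{-\lambda}\|\phi\|_\rho$ over $[\rho_0,\rho_1]$ is attained at some $\rho\le\rho_0/\delta$ or at some $\rho\ge\delta\rho_1$.
\end{lemma}

\begin{proof}
Suppose that this fails for each $\delta=1/j$. Rescaling at a maximizing radius, we find functions $\phi_j$ with $|\phi_j|$ subcaloric and
$$
\|\phi_j\|_1=1,\qquad\|\phi_j\|_\rho\le\rho^\lambda\quad\text{for }1/j\le\rho\le j.
$$
A subsequence converges locally uniformly in $\{p>0,\ t<0\}$ to a caloric function $\phi$ with $|\phi(z)|\le|z|^\lambda$. It extends calorically to $\{t<0\}$, and is a polynomial by Liouville's theorem. As $\lambda$ is not an integer, the bound forces $\phi=0$. Hence $\phi_j\to0$ in measure in $Q_2^-$, and \eqref{mean} contradicts $\|\phi_j\|_1=1$.
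\end{proof}

\begin{lemma}\label{dichotomy}
For each $\lambda\in(1,2)$ there is $C>0$ with the following property. Let $\kappa_j\to0^+$ and $z_j\in\overline{\{v>0\}}$ satisfy $|z_j|\le\kappa_j^{2-\lambda}$ and $v(z_j)=o(\kappa_j^2)$. Then, along a subsequence, one of the following holds:
\begin{itemize}
\item[(i)] $\|v^{z_j}-v\|_\rho\le C\kappa_j^{2-\lambda}\rho^\lambda$ for all $\rho\in[\kappa_j,1]$;
\item[(ii)] $v$ is $\delta_0$-flat in $Q_{\ell_j}(z_j)$, for some radii with $\inf_j\ell_j/\kappa_j>0$.
\end{itemize}
\end{lemma}

\begin{proof}
Take $\delta$ from Lemma \ref{three}, and $\rho_1<1$ such that $\|v-p\|_\rho\le\delta\rho^2/2$ for $\rho\le\rho_1$. For large $j$, let $\sigma_j$ be the least number in $[\kappa_j,\rho_1]$ such that
$$
\|v^{z_j}-p\|_\rho\le\delta\rho^2\quad\text{for all }\rho\in[\sigma_j,\rho_1].
$$
Since $z_j\to0$, we have $\sigma_j\to0$. Lemma \ref{three} applies to $\phi=v^{z_j}-v$ on $[\sigma_j,\rho_1]$. On this interval $\|\phi\|_\rho\le2\rho^2$, while $\|\phi\|_1\le C|z_j|\le C\sigma_j^{2-\lambda}$. Therefore
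\begin{equation}\label{close}
\|v^{z_j}-v\|_\rho\le C\sigma_j^{2-\lambda}\rho^\lambda\quad\text{for }\sigma_j\le\rho\le1.
\end{equation}
If $\sigma_j=\kappa_j$ for infinitely many $j$, this is (i).

Otherwise, $\|v^{z_j}-p\|_{\sigma_j}=\delta\sigma_j^2$ for large $j$. By (F1), a subsequence of $v_{\sigma_j,z_j}$ converges to a solution $U$ in $\R^{n+1}$ that has the origin on its free boundary. Moreover, $\|U-p\|_1=\delta$, and \eqref{close} gives $\|U-p\|_\rho\le C\rho^\lambda$ for $\rho\ge1$. By Lemma \ref{rigid}, the origin is a regular point of $U$. Hence $U$ is $\delta_0/2$-flat in some $Q_c$, and (ii) holds with $\ell_j=c\sigma_j$.
\end{proof}

\subsection*{Flatness at almost parabolic scales}

\begin{proposition}\label{flat}
Let the origin be active, and let $\eps\in(0,1/100)$. If $s>0$ is small and $X=(x,-s)$ satisfies
$$
|x|\le\sqrt s\,\log^2s,\qquad0<v(X)\le s^{1+3\eps},
$$
then $v$ is $\delta_0/2$-flat in $Q_\ell(X)$, where $\ell:=s^{1/2+\eps}$.
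\end{proposition}

\begin{proof}
It suffices to prove the conclusion along a subsequence of any sequence of such points with $s\to0$. We omit the index of $X$ and $s$. Apply Lemma \ref{dichotomy} with $\lambda=3/2$ and $\kappa_j=s^{1/2+\eps/2}$.

Suppose that (i) holds. Put $\eta:=\eps/20$ and $\rho:=s^{1/2-\eta}$, so that $|X|\le\rho^{1+\eta}$. Lemma \ref{period}, with exponent $\eta$, gives
$$
s\le C\rho^{3/2-\eta}\kappa_j^{1/2}+\rho^3\le Cs^{1-2\eta+\eps/4},
$$
which is false for small $s$.

Hence (ii) holds. By (F3), there is a free boundary point at time $-s$ within distance $2\sqrt{v(X)}=o(\ell)$ of $X$. At that point, from the positive side, $v=|Dv|=v_t=0$ and $D^2v=\nu\otimes\nu$, where $\nu$ is the spatial normal. Since $\ell=o(\ell_j)$, Taylor's formula and the bounds in (F3) show that $v$ is $o(1)$-flat in $Q_\ell(X)$.
\end{proof}

\section{Polynomial approximation near active points}\label{s5}

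This section contains the central estimate of the paper. It does not assume that $v$ is monotone.

\begin{theorem}\label{active}
Let the origin be active, and let $M\ge2$. There is $C>0$ such that, for all small $r$, the set $\pi(\Sigma\cap Q_r)$ is covered by at most $C$ intervals of length $Cr^M$.
\end{theorem}

\begin{proof}
Set $\eps:=1/(100M)$, fix an integer $N$ with $(N-1)\eps\ge2M+2$, and put $R:=\log(1/r)$. For $z\in\overline{Q_r}$, let
$$
w_z:=v^z-v,\qquad\cN(z):=\max_{r^M\le\rho\le1}\rho^{-2}\|w_z\|_\rho,\qquad
T:=\{z\in\overline{Q_r}:\ \cN(z)\le r^{1/3}\}.
$$
The function $\cN$ is continuous, so $T$ is compact, and $0\in T$. We always write $X=(x,-s)$. For $1\le k\le2N+1$, define
$$
\mathcal D_k:=\{X:\ r^{2M}/R\le s\le r,\ |x|\le kR\sqrt s\},\qquad
\Omega_k:=\{X\in\mathcal D_k:\ v(X)\ge s^{1+6\eps}\}.
$$

\medskip
\textsc{Step 1.} We record three estimates. First,
\begin{equation}\label{singular in T}
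\cN(z)\le Cr^{99/100}\quad\text{for }z\in\Sigma\cap Q_r.
\end{equation}
Indeed, given $r_j\to0$ and $z_j\in\Sigma\cap Q_{r_j}$, apply Lemma \ref{dichotomy} with $\lambda=2-\eps$ and $\kappa_j=r_j^{1/\eps}$. By (F3), alternative (ii) is impossible at a singular point. Alternative (i) gives $\cN(z_j)\le Cr_j^{1-M\eps}$, and \eqref{singular in T} follows.

Second, on $\mathcal D_{2N+1}$ we have $s^{10\eps}\ge r^{1/4}$. Using the definition of $T$ at the scale $CR\sqrt s$, we get
\begin{equation}\label{small}
|w_z|\le CR^2r^{1/3}s\le s^{1+10\eps}\quad\text{in }Q_{\sqrt s/2}(X),\qquad\text{for }z\in T,\ X\in\mathcal D_{2N+1}.
\end{equation}

Third, the quantity $\cN'(z):=\max_{X\in\Omega_1}|w_z(X)|/s$ satisfies
\begin{equation}\label{norms}
\cN'(z)\le CR^2\cN(z),\qquad\cN(z)\le C\cN'(z)+Cr^{1/2},\qquad z\in\overline{Q_r}.
\end{equation}
The first inequality is immediate. For $\rho\ge\sqrt r/2$, (F1) gives $\|w_z\|_\rho\le Cr\rho\le Cr^{1/2}\rho^2$. For $r^M\le\rho\le\sqrt r/2$, the points of $Q^-_{2\rho}$ with $s\ge\rho^2/R$ lie in $\mathcal D_1$. Since $v_{\rho,0}\to p$ and $p>0$ almost everywhere in $\{t<0\}$, the proportion of $Q_{2\rho}^-$ outside $\Omega_1$ tends to zero with $r$, uniformly in $\rho$. Then \eqref{mean} gives $\rho^{-2}\|w_z\|_\rho\le C\cN'(z)+\frac12\cN(z)$, which proves \eqref{norms}.

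\medskip
\textsc{Step 2.} For $F\in C(T)$, let $[F]_d$ be the distance in $C(T)$ from $F$ to the polynomials in $z$ of degree at most $d$. This is a seminorm. Set
$$
\Phi_d(X):=[\,z\mapsto w_z(X)\,]_d.
$$
The function $\Phi_d$ is bounded and continuous. By \eqref{small}, all the $v^z$ with $z\in T$ are positive in a common neighborhood of $\Omega_{2N+1}$, where the $w_z$ are therefore caloric. By the mean value property and the convexity of the seminorm, $\Phi_d$ is subcaloric there.

Let $X\in\Omega_{2N+1}$ have $s=r$. By (F1), $v$ is positive in a cylinder of radius $cr^{1/2+3\eps}$ around $X$. Interior estimates and Taylor's formula for $z\mapsto v(X+z)$ on $\overline{Q_r}$ give
\begin{equation}\label{initial}
\Phi_N(X)\le Cr^{N/3}\le Cr^{2M+2}.
\end{equation}

\medskip
\textsc{Step 3.} We claim that, if $X\in\mathcal D_{k-1}$ and $v(X)=s^{1+6\eps}$, then, for every $d\ge1$,
\begin{equation}\label{boundary}
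\Phi_{Nd}(X)\le Cr^\eps\max_{\Omega_k}\Phi_d+Cr^{2M+2}.
\end{equation}
By Proposition \ref{flat} and \eqref{small}, all the $v^z$ with $z\in T$ are $\delta_0$-flat in $Q_\ell(X)$, $\ell=s^{1/2+\eps}$, in a common direction $e$. Put $h:=s^{1/2+2\eps}$ and
$$
f_z(\xi):=h^{-2}v^z(x+h\xi e,-s).
$$
Then $0<f_z(0)\le2s^{2\eps}$. By (F3), there is $\xi_z\in[-Cs^\eps,0)$ such that $f_z(\xi_z)=f_z'(\xi_z)=0$ and, on $[\xi_z,N]$,
$$
f_z''\ge1/2,\qquad|f_z^{(j)}|\le C_js^{(j-2)\eps}\quad\text{for }j\ge2.
$$
In particular, the points $X_i:=(x+ihe,-s)$, $0\le i\le N$, belong to $\Omega_k$.

Let $\Pi_z$ be the polynomial of degree at most $N$ that interpolates $f_z$ at $0,1,\dots,N$. It differs from $f_z$ by at most $Cs^{(N-1)\eps}$ in $C^2([\xi_z,N])$, and $|\Pi_z'''|\le Cs^\eps$ on $[-1,1]$. Hence $\Pi_z''\ge1/3$ on $[-1,1]$, and
\begin{equation}\label{minimum}
\Big|\min_{[-1,1]}\Pi_z\Big|\le Cs^{(N-1)\eps}.
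\end{equation}
If $L_0,\dots,L_N$ is the Lagrange basis for these nodes, then
$$
\Pi_z=\Pi_0+\sum_{i=0}^Nb_i(z)L_i,\qquad b_i(z):=h^{-2}w_z(X_i),\qquad|b_i(z)|\le s^{6\eps}.
$$
For $b\in\R^{N+1}$, let $F(b):=\min_{[-1,1]}(\Pi_0+\sum_ib_iL_i)$. By uniform convexity and the implicit function theorem, $F$ is smooth on a ball $\{|b|\le c\}$, with bounds independent of $X$ and $r$. The minimum is attained at a point $\xi(b)$ with $|\xi(b)|\le C(s^\eps+|b|)$, and $\partial_iF(b)=L_i(\xi(b))$. Thus $\partial_iF(0)=\delta_{i0}+O(s^\eps)$.

Let $\mathcal Q(b)$ be the Taylor polynomial of degree $N$ of $b_0-F(b)$ at $b=0$. Then $|D\mathcal Q|\le Cs^\eps$ for $|b|\le s^\eps$, and \eqref{minimum} gives
$$
|b_0(z)-\mathcal Q(b(z))|\le Cs^{(N-1)\eps}\quad\text{for }z\in T.
$$
Let $\tilde b_i$ be a best approximation of $b_i$ on $T$ of degree at most $d$, so that $|\tilde b_i|\le2s^{6\eps}$ on $T$. The polynomial $\mathcal Q(\tilde b(z))$ has degree at most $Nd$, whence
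$$
[b_0]_{Nd}\le Cs^\eps\max_i[b_i]_d+Cs^{(N-1)\eps}.
$$
Multiplying by $h^2$ and using $s\le r$, we obtain \eqref{boundary}.

\medskip
\textsc{Step 4.} Let $k\ge3$, and let $B$ be the right-hand side of \eqref{boundary}, with $C$ at least the constant in \eqref{initial}. Define $\Psi:=(\Phi_{Nd}-B)_+$ on $\Omega_{k-1}$, and $\Psi:=0$ on the rest of $\mathcal D_{k-1}$. By Steps 2 and 3, $\Psi$ is bounded, continuous and subcaloric on $\mathcal D_{k-1}$, and it vanishes for $s=r$. By \eqref{local}, $\Psi\le Cr^{-nM}e^{-R^2/8}\le r^{2M+2}$ on $\mathcal D_{k-2}$. Therefore
$$
\max_{\Omega_{k-2}}\Phi_{Nd}\le Cr^\eps\max_{\Omega_k}\Phi_d+Cr^{2M+2}.
$$
Starting from $k=2N+1$ and $d=1$, and iterating $N$ times, we find
$$
\max_{\Omega_1}\Phi_{N^N}\le Cr^{2M+2}.
$$
Since $s\ge r^{2M}/R$, for each $X\in\Omega_1$ there is a polynomial $P_X$ of degree at most $N^N$ such that
\begin{equation}\label{approx}
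|w_z(X)/s-P_X(z)|\le r\quad\text{for all }z\in T.
\end{equation}
By uniform continuity on $\Omega_1\times T$, we may assume that only finitely many distinct polynomials occur.

\medskip
\textsc{Step 5.} Among the $P_X$, choose a basis $P_1,\dots,P_J$ of their span whose determinant, with respect to some fixed basis, has the largest modulus. By Cramer's rule, each $P_X$ is a combination of $P_1,\dots,P_J$ with coefficients in $[-1,1]$. Also, $J\le C(n,N)$. Let
$$
A:=\{z\in\overline{Q_r}:\ |P_j(z)|\le r^{1/2}\text{ for }1\le j\le J\}.
$$
By \eqref{singular in T}, \eqref{norms} and \eqref{approx}, we have $\Sigma\cap Q_r\subset A\cap T$. If $z\in A\cap T$, then $\cN'(z)\le Cr^{1/2}$ by \eqref{approx}, and so $\cN(z)\le Cr^{1/2}<r^{1/3}$ by \eqref{norms}. Hence $A\cap T$ is both open and closed in $A$. By (S), it consists of at most $C$ components of $A$, and two points of one component are joined in $T$ by a curve of length at most $C$.

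\medskip
\textsc{Step 6.} It remains to bound the variation of time along such a curve. Put $\rho:=r^M$. Let $z=(x,t)$ and $\bar z=(\bar x,\bar t)$ belong to $T$, with $\bar t\le t$ and $|\bar z-z|\le\rho^{1+\eps}$. Since
$$
v^{\bar z-z}-v=w_{\bar z}-w_z(\bar z-z+\cdot),
$$
we have $\|v^{\bar z-z}-v\|_\rho\le5r^{1/3}\rho^2$. By Lemma \ref{period}, and because $\rho^{3\eps}=r^{3/100}$,
$$
|\bar t-t|\le5r^{1/3}\rho^{2-\eps}+\rho^3<\rho^{2+2\eps}.
$$
Thus two points of $T$ at parabolic distance exactly $\rho^{1+\eps}$ are at that same distance in space. Cut the curve successively at its first exit from the cylinder of radius $\rho^{1+\eps}$ around the previous cut. There are at most $C\rho^{-1-\eps}$ arcs, and time changes by at most $\rho^{2+2\eps}$ on each. The total change is at most $C\rho=Cr^M$.
\end{proof}

\section{Double points}\label{s6}

We now consider the singular points whose blow-up vanishes on a hyperplane. We prove a cubic expansion for arbitrary solutions. It implies that decreasing solutions have no such points, and that increasing solutions split into two smooth fronts before each of them.

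\subsection*{The cubic expansion}
The next proof adapts the frequency method of \cite{FRS24,FS19}. Its first step is a parabolic version of the frequency gap in \cite{FSa}, and its second step is in the spirit of the decay at odd frequencies in \cite{SY23}; compare \cite{Col}.

\begin{proposition}\label{expansion}
There is $\alpha=\alpha(n)\in(0,1/2)$ with the following property. Let $0\in\Sigma$ and $p=x_n^2/2$. Then there are numbers $a_\pm$, $c_\pm$ and quadratic forms $q_\pm(x')$ such that the functions $g_\pm:=q_\pm(x')\mp a_\pm t$ satisfy $g_+\ge g_-$ for $t\le0$, and
$$
\|v-V\|_\rho\le C\rho^{3+\alpha},\qquad
V:=\sum_\pm\Big(\tfrac12\xi_\pm^2+c_\pm\xi_\pm^3\Big)\chi_{\{\pm\xi_\pm>0\}},\quad\xi_\pm:=x_n-g_\pm,
$$
for all small $\rho$.
\end{proposition}

\begin{proof}
\textsc{Step 1.} We claim that $E:=W_3(\omega_3)\ge\cO$. Put
$$
W:=W_2(\omega_2),\qquad\mathcal H:=\|\omega_2\|^2,\qquad I:=-\langle\mu_2,\omega_2\rangle\ge0.
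$$
Since $\omega_2\to0$ in $H^1$, \eqref{weiss} gives $W\ge\cO$. If the claim fails, \eqref{weiss} gives $E=e^\tau(W-\mathcal H/2)\le-c<0$ for large $\tau$. Then $\mathcal H\ge ce^{-\tau}$, and $\mathcal F:=W/\mathcal H$ satisfies $\cO\le\mathcal F\le1/2-ce^{-\tau}$. By \eqref{flow}, $\dot{\mathcal H}=-2(W+I)+\cO$. Together with \eqref{weiss}, this shows that $\hat\omega:=\omega_2/\|\omega_2\|$ satisfies
$$
\dot{\mathcal F}\le-2\|\partial_\tau\hat\omega\|^2-2\frac{I(W+I)}{\mathcal H^2}+\cO
\le-2\|\partial_\tau\hat\omega\|^2-2\Big(\frac I{\mathcal H}\Big)^2+\cO.
$$
Hence $\mathcal F\to(\lambda-2)/2$ for some $\lambda\in[2,3)$, and $\partial_\tau\hat\omega\to0$ and $I/\mathcal H\to0$ along a sequence of times. Along a subsequence, $\hat\omega$ converges weakly in $H^1$ to some $q$ with $\|q\|=1$. Moreover, $q\ge0$ on $\{y_n=0\}$ and, by \eqref{flow},
$$
\nu:=-\Delta q+\tfrac12y\cdot Dq-\tfrac\lambda2q
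$$
is a nonnegative measure supported on that hyperplane.

Let $f(\xi)$ be the Gaussian average in $y'$ of $q(y',\xi)+q(y',-\xi)$. Then
$$
f''-\tfrac\xi2f'+\tfrac\lambda2f=0\quad\text{for }\xi>0,\qquad f(0)\ge0,\qquad f'(0^+)\le0,
$$
and $f'(0^+)=0$ only if $\nu=0$. Being a Gaussian square-integrable solution of Hermite's equation, $f$ grows polynomially together with its derivatives. The function $f_3:=f'''$ solves the same equation with $\lambda-3$ in place of $\lambda$, and
$$
f_3(0)=-\tfrac{\lambda-1}2f'(0^+)\ge0,\qquad f_3'(0)=\tfrac{\lambda(\lambda-2)}4f(0)\ge0.
$$
Thus
$$
\int_0^\infty\Big((f_3')^2+\tfrac{3-\lambda}2f_3^2\Big)e^{-\xi^2/4}\,d\xi=-f_3(0)f_3'(0)\le0.
$$
It follows that $f_3=0$, and so $\nu=0$. Therefore $\lambda=2$, and $q$ is a homogeneous caloric polynomial of degree two, nonnegative on $\{x_n=0,\ t\le0\}$.

We exclude this by Monneau's argument \cite{M03}. For $\tilde p\in\mathcal P$, \eqref{flow} gives
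$$
\frac{d}{d\tau}\|\omega_2+p-\tilde p\|^2=-2W-2\langle\mu_2,\tilde p\rangle+\cO\le\cO.
$$
Hence $\|\omega_2+p-\tilde p\|^2\ge\|p-\tilde p\|^2+\cO$. Expanding and dividing by $\|\omega_2\|$, we get $\langle q,p-\tilde p\rangle\ge0$. The polynomial $q_0:=|x'|^2-t-(n-\frac12)x_n^2$ is caloric. For each $\delta>0$, we have $\tilde p:=p+\eps(q+\delta q_0)\in\mathcal P$ if $\eps>0$ is small. So $\langle q,q+\delta q_0\rangle\le0$ for all $\delta>0$, contradicting $\|q\|=1$.

\medskip
\textsc{Step 2.} Write $\omega:=\omega_3$ and $\mu:=\mu_3$. By Step 1 and \eqref{flow}, $\frac d{d\tau}\|\omega\|^2\le\cO$, so $\|\omega\|$ is bounded. If $\phi$ is bounded and $H|\phi|\ge-C|z|^2$ in a backward neighborhood of the origin, then comparison with the heat evolution from the time $-4\rho^2$ and the Cauchy--Schwarz inequality give
\begin{equation}\label{kernel}
\|\phi\|_\rho\le C\|(\zeta\phi)(2\rho\,\cdot,-4\rho^2)\|+C\rho^4,
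\end{equation}
for any cutoff $\zeta$ supported in that neighborhood and equal to one near $x=0$. In particular, $\|v-p\|_\rho\le C\rho^3$. Thus $|y_n|\le Ce^{-\tau/4}(1+|y|)^{3/2}$ on $\{\mu>0\}$. It follows that
\begin{equation}\label{J}
\mathcal J:=\langle\mu,|y_n|(1+|y|^2)\rangle\le C,\qquad\int_\tau^{\tau+1}\mathcal J\le Ce^{-\tau/4}.
\end{equation}
For the second bound, we used $\int_\tau^{\tau+1}\langle\mu,(1+|y|^2)^2\rangle\le C$, which follows from testing \eqref{flow} with $(1+|y|^2)^2$.

For $k\ge1$, let $\mathcal K_k$ be the space of functions that coincide, on each half-space $\{\pm y_n>0\}$, with a homogeneous caloric polynomial of degree $k$ that is odd in $y_n$. These are the Dirichlet eigenspaces of $-\Delta+\frac12y\cdot D$ on $\{y_n\ne0\}$, with eigenvalues $k/2$. Let $\{\psi_i\}$ be a basis of $\mathcal K_1\oplus\mathcal K_2\oplus\mathcal K_3$. We claim that, for some $K=K(n)$,
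\begin{equation}\label{coercive}
\|h\|^2\le KW_3(h)+K^2\sum_iW_3(h,\psi_i)^2
\end{equation}
for all $h\in H^1$ with $h\perp\mathcal K_3$ and $h\ge0$ on $\{y_n=0\}$.

If not, compactness yields such an $h$ with $\|h\|=1$, $W_3(h)\le0$ and $W_3(h,\psi_i)=0$ for all $i$. Integrating by parts, $W_3(h,6|y_n|-|y_n|^3)$ is a negative multiple of the Gaussian integral of $h$ over $\{y_n=0\}$. So $h$ vanishes on that hyperplane. Then $W_3(h,\psi)=\frac{k-3}2\langle h,\psi\rangle$ for $\psi\in\mathcal K_k$. Hence $h$ is also orthogonal to $\mathcal K_1$ and $\mathcal K_2$, and $W_3(h)\ge1/2$, a contradiction.

Write $\omega=\bar q+h$, with $\bar q\in\mathcal K_3$ and $h\perp\mathcal K_3$. We have $W_3(\bar q,\psi_i)=0$ and $W_3(\bar q)=0$. By \eqref{flow}, and since $\langle\mu,\omega\rangle\le0$,
\begin{gather*}
|W_3(h,\psi_i)|\le C_n(\|\dot\omega\|+\mathcal J)+\cO,\\
E+W_3(h)=2W_3(\omega,h)\le2\|\dot\omega\|\,\|h\|+C\mathcal J+\cO.
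\end{gather*}
Combining these with \eqref{coercive} and $\mathcal J^2\le C\mathcal J$, we obtain
\begin{equation}\label{loj}
E+c_n\|h\|^2\le C_n\|\dot\omega\|^2+C\mathcal J+\cO.
\end{equation}
By \eqref{weiss}, $\dot E\le-c_nE+C\mathcal J+\cO$. In view of \eqref{J}, $E\le Ce^{-\alpha\tau}$ for some $\alpha=\alpha(n)\in(0,1/2)$. By Step 1 and \eqref{weiss}, $\int_\tau^\infty\|\dot\omega\|^2\le Ce^{-\alpha\tau}$. Summing over unit intervals, we find that $\omega$ has a limit $q$, with
$$
\|\omega-q\|\le Ce^{-\alpha\tau/2}.
$$
Integrating \eqref{loj} over $[\tau,\tau+1]$ shows that $q\in\mathcal K_3$.

\medskip
\textsc{Step 3.} The homogeneous extension of $q$ has the form $-x_ng_\pm+c_\pm x_n^3$ on $\{\pm x_n>0\}$, with $g_\pm$ as in the statement and $6c_\pm=Hg_\pm$. It is supercaloric in $\{t<0\}$, because $v-p$ is. The jump of $\partial_nq$ then gives $g_+\ge g_-$. So the two terms of $V$ have disjoint positivity sets for $t\le0$, and a direct computation near the origin gives
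$$
V\ge0,\qquad V=p+q+O(|z|^4),\qquad HV=\chi_{\{V>0\}}+O(|z|^2).
$$
By Kato's inequality, $H|v-V|\ge-C|z|^2$. We conclude by \eqref{kernel}.
\end{proof}

\begin{corollary}\label{sign}
If $v_t<0$ in $\{v>0\}$, there are no double points. If $v_t>0$ in $\{v>0\}$, then $a_+>0$ and $a_->0$ at every double point.
\end{corollary}

\begin{proof}
By interior estimates, $v_t(\pm\rho e_n,-\rho^2)=a_\pm\rho+O(\rho^{1+\alpha})$. By Lemma \ref{hopf}, $a_+$ and $a_-$ are nonzero and have the sign of $v_t$. Finally, $g_+\ge g_-$ for $t\le0$ implies $a_++a_-\ge0$.
\end{proof}

\subsection*{Colliding fronts}
Assume now that $v_t>0$ in $\{v>0\}$. For $k\in\mathbb N$, let $\Sigma^k$ be the set of double points at which, after a translation and a rotation, Proposition \ref{expansion} holds for $\rho\le1/k$ with $C=k$, with $a_\pm\ge1/k$, and with all the coefficients bounded by $k$. Every double point belongs to some $\Sigma^k$. Put $\eta:=\alpha/20$.

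\begin{lemma}\label{split}
There is $s_0=s_0(n,k)>0$ such that, if $0\in\Sigma^k$ and $p=x_n^2/2$, then $v$ vanishes on the graph $\{x_n=(g_++g_-)/2\}$ in the region
$$
\mathcal C:=\{(x,-s):\ 0<s<s_0,\ |x|<s^{1/2-\eta}\}.
$$
\end{lemma}

\begin{proof}
Let $(\bar x',b,-s)\in\mathcal C$ lie on the graph. Put
$$
\rho:=s^{1/2-\eta},\qquad\ell:=\rho^{1+\alpha/2},\qquad d:=(a_++a_-)s/8,
$$
so that $\rho\ell=o(d)$ as $s\to0$. Since $q_+\ge q_-$, we have $\pm(g_\pm(\bar x',-s)-b)\ge4d$. Consider the box
$$
|x'-\bar x'|\le\ell,\qquad\xi:=|x_n-b|\le\ell,\qquad-s-\ell^2\le t\le-s.
$$
In it, the functions $g_\pm$ vary by at most $C\rho\ell\le d$. Proposition \ref{expansion} thus gives $v\le\frac12(\xi-2d)_+^2+\delta\ell^2$ in the box, with $\delta:=C\rho$. The function
$$
\Phi:=(\tfrac12-n\delta)(\xi-d)_+^2+\delta\big(|x'-\bar x'|^2-s-t\big)
$$
satisfies $\Phi\ge0$ and $H\Phi\le1$ there. Since $\delta\ell=o(d)$, its first term exceeds $\frac12(\xi-2d)_+^2$ by at least $d\xi/8$ when $2d\le\xi\le\ell$. Hence $v\le\Phi$ on the parabolic boundary of the box. By comparison, $v(\bar x',b,-s)\le\Phi(\bar x',b,-s)=0$.
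\end{proof}

Since $Dv$ also vanishes on the graph, the parts $v_+$ and $v_-$ of $v$ above and below it, extended by zero, are solutions in $\mathcal C$. They satisfy
\begin{equation}\label{sides}
v=v_++v_-,\qquad|v_\pm-\tfrac12(\pm x_n)_+^2|\le C|z|^3.
\end{equation}

\begin{theorem}\label{double}
Let $0\in\Sigma^k$, and let $M\ge2$. There is $C>0$ such that, for all small $r$, the set $\pi(\Sigma^k\cap Q_r)$ is covered by at most $C$ intervals of length $Cr^M$.
\end{theorem}

\begin{proof}
Assume that $p=x_n^2/2$, and put $R:=\log(1/r)$ and $\sigma:=r^M$.

\medskip
\textsc{Step 1.} We let the two sides evolve independently. Let $\tilde v_\pm$ solve \eqref{eq} in $B_{2R\sqrt r}\times(-r,r)$, with $v_\pm(\cdot,-r)$ as initial and as time-independent lateral data. By \eqref{sides} and the maximum principle, $\tilde v_\pm$ is $o(1)$-flat in $Q_{\sqrt r}$, in the direction $\pm e_n$. By (F3), its free boundary in $Q_{\sqrt r/2}$ is a graph $\{x_n=G_\pm(x',t)\}$, and $G_\pm=o(\sqrt r)$ by (F1). Let $U_\pm$ be a smooth extension of $\tilde v_\pm$ from its positivity set to $Q_{\sqrt r/4}$. The derivatives of parabolic order $j$ of $G_\pm$ and of $U_\pm$ are bounded by $C_jr^{(1-j)/2}$ and $C_jr^{(2-j)/2}$, respectively.

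\medskip
\textsc{Step 2.} Let $\bar z=(\bar x,\bar t)\in\Sigma^k\cap Q_r$, with blow-up $\frac12(x\cdot e)^2$. Comparing the expansions at $0$ and at $\bar z$ at the time $-r$, we may choose the sign of $e$ so that $e=e_n+o(1)$ as $r\to0$. Let $\bar a_\pm$ be the coefficients, and $\bar v_\pm$ the two parts of $v$, associated with $\bar z$.

We claim that $\bar v_\pm=v_\pm$ in $B_{2R\sqrt r}\times\{-r\}$. At that time, the graph given by Lemma \ref{split} for $\bar z$ lies, within $B_{4R\sqrt r}$, in the strip $\{|x_n|<R\sqrt r\}$. Apply \eqref{sides} and (F3) to $v_+$ in the cylinders $Q_{\sqrt r/2}((x',0),-r)$. We find that, if $v_+(x,-r)>0$, then $v(\cdot,-r)>0$ on the vertical segment from $x$ up to the height $2R\sqrt r$. So $x$ lies above the graph associated with $\bar z$. This proves $v_+\le\bar v_+$, and likewise $v_-\le\bar v_-$. The sums agree, so the claim follows.

We can therefore apply \eqref{local}, centered at $\bar z$, to $|\bar v_\pm-\tilde v_\pm|$ for $\sigma^2/2\le s\le\bar t+r$. It gives
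$$
|v-U_\pm|\le C\sigma^{-n/2}e^{-R^2/8}\le\sigma^4\quad\text{in }Q_{\sigma/2}(\bar x\pm\sigma e,\bar t-\sigma^2).
$$
On this cylinder, Proposition \ref{expansion} shows that $v$ is within $C\sigma^{3+\alpha}$ of a polynomial of parabolic degree three. Also, $U_\pm$ is within $C\sigma^4/r\le\sigma^{3+\alpha}$ of its Taylor polynomial of that degree at $\bar z$. Comparing coefficients, at $\bar z$ we have
$$
DU_\pm=O(\sigma^2),\qquad D^2U_\pm=e\otimes e+O(\sigma),\qquad\partial_tDU_\pm=\pm\bar a_\pm e+o(1).
$$
The function $\partial_nU_\pm$ vanishes on the graph of $G_\pm$, and $\partial_{nn}U_\pm\ge1/4$ within distance $c\sqrt r$ of it. Hence $G_\pm(\bar x',\bar t)=\bar x_n+O(\sigma^2)$. Differentiating $\partial_nU_\pm(x',G_\pm,t)=0$, we obtain, at $(\bar x',\bar t)$,
$$
D_{x'}G_\pm=-\frac{e'}{e\cdot e_n}+O(\sigma),\qquad\partial_tG_\pm=\mp\bar a_\pm+o(1).
$$

\medskip
\textsc{Step 3.} Let $P$ be the Taylor polynomial of degree $2M+3$ of $G_+-G_-$ at the origin. It approximates $G_+-G_-$ and its first derivatives to within $\sigma$ on $\{|(x',t)|\le r\}$. By Step 2, for a suitable constant $C_0$, every point of $\Sigma^k\cap Q_r$ gives a point $(\bar x',\bar t,\xi)$ of the set
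$$
A:=\{(x',t,\xi):\ |(x',t)|\le r,\ |\xi|\le1/2,\ P=C_0\sigma\xi,\ |D_{x'}P|\le C_0\sigma,\ P_t\le-1/k\}.
$$
Along a curve in $A$, we have $P_t\,dt=C_0\sigma\,d\xi-D_{x'}P\cdot dx'$. So time changes by at most $C\sigma$ times the length of the curve. The result follows from (S).
\end{proof}

\section{Regularity outside a set of times of dimension zero}\label{s7}

We now combine the two covering theorems. We write $\dim_{\mathcal H}$ and $\dim_{\mathcal P}$ for the Hausdorff and the packing dimension, and recall that $\dim_{\mathcal H}\le\dim_{\mathcal P}$.

\begin{lemma}\label{cover}
Let $Z\subset\R^{n+1}$. Assume that, for every $z\in Z$ and $M\ge2$, there is $C>0$ such that $\pi(Z\cap Q_r(z))$ is covered by at most $C$ intervals of length $Cr^M$, for all small $r$. Then $\dim_{\mathcal P}\pi(Z)=0$.
\end{lemma}

\begin{proof}
Fix $M$. Let $Z_j$ be the set of $z\in Z\cap Q_j$ for which the hypothesis holds with $C=j$ for all $r<1/j$. We can cover $Z_j$ by $C_jr^{-n-2}$ cylinders $Q_r(z)$ with $z\in Z_j$. Hence $\pi(Z_j)$ has upper box dimension at most $(n+2)/M$. Since $Z=\bigcup_jZ_j$, we get $\dim_{\mathcal P}\pi(Z)\le(n+2)/M$, and $M$ is arbitrary.
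\end{proof}

\subsection*{Regularity of the depletion interface}

\begin{theorem}\label{main}
Let $v$ be a solution of \eqref{eq} in an open subset of $\R^{n+1}$, and assume that either $v_t<0$ in $\{v>0\}$ or $v_t>0$ in $\{v>0\}$. Then the set $\mathcal S=\pi(\Sigma)$ of singular times satisfies
$$
\dim_{\mathcal H}\mathcal S=\dim_{\mathcal P}\mathcal S=0.
$$
For each $t_0\notin\mathcal S$, the free boundary is a $C^\infty$ graph over a spatial direction in a space-time neighborhood of each of its points at time $t_0$.
\end{theorem}

\begin{proof}
By Lemma \ref{hopf}, every singular point is active or double. The set of active points satisfies the hypothesis of Lemma \ref{cover}, by Theorem \ref{active}. By Corollary \ref{sign}, double points occur only in the increasing case, and they form the union of the sets $\Sigma^k$. Each of these satisfies the hypothesis of Lemma \ref{cover}, by Theorem \ref{double}. Packing dimension is countably stable, so the first assertion follows. The second is (F3).
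\end{proof}

\begin{remark}
Theorem \ref{main} applies to the one-phase Stefan problem through the formulation used in \cite{FRS24}. It also applies to the depletion of a bounded tissue with $v=1$ on the parabolic boundary. In that case $v_t\le0$ by comparison, and $v<1$ in the interior. If $v_t(x,t)=0$ at a point where $v>0$, the strong maximum principle gives $v_t=0$ on $\{x\}\times(0,t]$. Then $v(x,t)=1$, which is impossible.
\end{remark}

\begin{theorem}\label{continuity}
Let $v$ be any solution of \eqref{eq}, and define $v_t:=0$ on $\{v=0\}$. There is a set $\mathcal T\subset\R$, with $\dim_{\mathcal P}\mathcal T=0$, such that $v_t$ is continuous at every point $(x,t)$ with $t\notin\mathcal T$.
\end{theorem}

\begin{proof}
Let $\mathcal T$ be the set of times of the active points. By Theorem \ref{active} and Lemma \ref{cover}, $\dim_{\mathcal P}\mathcal T=0$. Continuity is clear away from $\Gamma_v$, and holds at regular points by (F3). Let $z$ be singular and not active. By Lemma \ref{hopf}, its blow-up $p$ does not depend on $t$, so $v_{\rho,z}\to p$ in $\R^{n+1}$. The functions $|\partial_tv_{\rho,z}|$ are bounded and subcaloric, and they tend to zero in $\{p>0\}$, hence almost everywhere. By \eqref{mean}, they tend to zero uniformly in $Q_1$.
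\end{proof}

\subsection*{Regularity of the joint free boundary}
We return to system \eqref{system}, with $\gamma>0$ and with $v^\theta$ replaced by $\chi_{\{v>0\}}$. As in \cite{ATU26}, the joint free boundary $\Gamma$ is the set of common zeros $z$ of $u$ and $v$ such that $u+v$ does not vanish identically in any cylinder $Q_\rho^-(z)$.

\begin{corollary}\label{joint}
Let $(u,v)\ge0$ be a bounded solution of this system, with $v$ strictly monotone. Let $z_0=(x_0,t_0)\in\Gamma$, with $t_0$ outside the zero-dimensional set $\mathcal S$. Then, for some $r>0$,
$$
\Gamma\cap Q_r^-(z_0)=\Gamma_v\cap Q_r^-(z_0),
$$
and this set is a $C^\infty$ hypersurface.
\end{corollary}

\begin{proof}
If $v$ vanished in a backward cylinder at a point of $\Gamma$, so would $u$, by the strong maximum principle. Hence $\Gamma\subset\Gamma_v$, as in \cite[Proposition 3.2]{ATU26}, and (F1) gives $\Gamma=\Gamma_v\cap\{u=0\}$. By Theorem \ref{main}, near $z_0$ and after a rotation, $\{v=0\}=\{x_n\le G(x',t)\}$ with $G$ smooth. The function $u$ is nonnegative and caloric in $\{x_n<G\}$. It is $C^1$ in space and has a minimum at $z_0$, so $u(z_0)=|Du(z_0)|=0$. By Hopf's lemma and the strong maximum principle, $u=0$ in $\{x_n\le G\}\cap Q_r^-(z_0)$ for some $r>0$.
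\end{proof}

\begin{remark}
The results above concern $\theta=0$ only. For $\theta\in(0,1)$, one expects the depleted region near a singularity to be thinner than the parabolic scale by a power, so that Proposition \ref{flat} would fail. We do not know whether Theorem \ref{main} holds in that range, or whether $\mathcal S$ is locally finite when $\theta=0$.
\end{remark}

\end{document}
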